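\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tN}{\widetilde N}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Ric}{Ric}
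\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Einstein--Euler systems with rapid rotation]
{Einstein--Euler systems with rapid rotation:\\ relativistic stars and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C55, 35Q75, 35A15, 85A15}
\keywords{Einstein--Euler system, rotating stars, fluid rings, variational methods}

\begin{document}

\begin{abstract}
We prove that the Einstein--Euler system has stationary, asymptotically flat
rotating stars with a prescribed rotation law of arbitrary size, when the speed
of light is large. We also construct rigidly rotating fluid tori with prescribed
rest mass and large angular momentum. No uniqueness or nondegeneracy of the
Newtonian equilibria is needed. The Newtonian limit of the solutions is
identified.
\end{abstract}
\maketitle

\section{Introduction and main results}

\noindent
This paper deals with stationary solutions of the Einstein--Euler system
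\begin{equation}\label{EE}
\begin{cases}
G_{ab}=8\pi c^{-4}\,T_{ab},\qquad \nabla^aT_{ab}=0,\\[2pt]
T_{ab}=\big(c^2\rho+A(\rho)+p(\rho)\big)u_au_b+p(\rho)g_{ab}
\end{cases}
\end{equation}
on $\R^4$, with coordinates $x^0=ct$ and $x=(x_1,x_2,x_3)$. Here $G_{ab}$ is the
Einstein tensor of a Lorentzian metric $g$, $c$ is the speed of light, and the
gravitational constant is $1$. The fluid has rest mass density $\rho$,
four-velocity $u$ with $g(u,u)=-1$, pressure $p(\rho)$ and internal energy
density $A(\rho)=\rho\int_0^\rho p(t)t^{-2}\ud t$. System \eqref{EE} is the
standard model of a rotating neutron star. Its physics and its numerical
treatment are surveyed in \cite{FS}.

Write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. In the Newtonian theory, a fluid
rotating about the $z$-axis with angular velocity $\Omega(r^2)$ is in
equilibrium if, for a constant $\alpha$,
\begin{equation}\label{EP}
A'(\rho)=U_\rho-V(r)-\alpha\ \text{ in }\{\rho>0\},\qquad
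U_\rho=\rho*\frac1{|x|},\qquad V'(r)=-r\,\Omega(r^2)^2 .
\end{equation}
Lichtenstein \cite{Lich} obtained slowly rotating solutions by perturbation. He
also constructed the thin homogeneous rings studied by Kowalewsky, Poincar\'e
and Dyson \cite{Dyson}. Expansions for compressible rings are given in
\cite{Ost}. Li \cite{Li} treated rigid rotation variationally, McCann
\cite{McC} constructed binary stars, and Strauss and Wu \cite{SW} reached rapid
rotation by global continuation. The basic existence result without a smallness
assumption on the rotation is due to Auchmuty and Beals. We call a function on
$\R^3$ \emph{symmetric} if it depends only on $r$ and $|z|$.

\begin{theoremletter}[see \cite{AB}]
Let $p$ be continuous and strictly increasing, with $\rho^{-4/3}p(\rho)$ tending
to $0$ as $\rho\to0$ and to $\infty$ as $\rho\to\infty$. Suppose that
$V(r)=o(1/r)$ as $r\to\infty$. Then, for every $M>0$, the energy
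\begin{equation}\label{AB}
\int_{\R^3}\Big(A(\rho)+V\rho-\frac12\rho U_\rho\Big)\ud x
\end{equation}
has a minimizer among symmetric densities of mass $M$ which is continuous, has
compact support and solves \eqref{EP}.
\end{theoremletter}

\noindent
Much less has been proved for \eqref{EE}. The results of Heilig and of Makino
can be summarized as follows.

\begin{theoremletter}[see \cite{Hei,Mak}]
For suitable equations of state, \eqref{EE} has stationary axisymmetric
solutions describing a bounded, rigidly rotating body, provided that $c$ is
large and the angular velocity is small.
\end{theoremletter}

\noindent
These stars are almost spherical. The rotating solutions for elastic and
collisionless matter in \cite{ABS,AKR} are also close to nonrotating states, and
the explicit solution in \cite{NM} is an infinitely thin disk without pressure.
Rapidly rotating relativistic stars \cite{KEH,FS} and relativistic fluid rings
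\cite{AKM,FHA} have long been computed numerically. To the best of our
knowledge, their existence has not been proved, even for large $c$. The implicit
function theorem would require the nondegeneracy of a rapidly rotating Newtonian
star, and Theorem A gives no such information.

\vskip3pt\noindent
Our purpose is to prove a relativistic version of Theorem A, with no restriction
on the size of the rotation, and to construct rigidly rotating relativistic
rings. The hypotheses are:
\begin{itemize}
\item[$(p_1)$] $p\in C([0,\infty))\cap C^1((0,\infty))$, $p(0)=0$, $p'>0$, and
$\rho^{1-\gamma}p'(\rho)$ has a finite positive limit as $\rho\to0$, for some
$\gamma>4/3$.
\item[$(p_2)$] $\rho^{-4/3}p(\rho)\to\infty$ as $\rho\to\infty$.
\item[$(\Omega)$] $\Omega$ is smooth and positive on a neighborhood of
$[0,\infty)$, and $V(r):=\frac12\int_{r^2}^\infty\Omega(s)^2\ud s$ is finite and
is $o(1/r)$ as $r\to\infty$.
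\end{itemize}
Every polytrope $p=k\rho^\gamma$ with $\gamma>4/3$ satisfies $(p_1)$ and $(p_2)$.

Let $\eta=\operatorname{diag}(-1,1,1,1)$ and $\xi=x_1\partial_2-x_2\partial_1$.
A tensor field on $\R^4$ is called \emph{invariant} if it is independent of
$x^0$ and is preserved by the rotations about the $z$-axis, by $z\mapsto-z$ and
by $(x^0,x_2)\mapsto(-x^0,-x_2)$. A \emph{rotating star} is a solution of
\eqref{EE} with the following properties.
\begin{itemize}
\item[(a)] $\rho\geq0$ is invariant, H\"older continuous, compactly supported in
$x$, and $C^1$ where it is positive. The metric is invariant, of class
$C^{2,\beta}_{\rm loc}(\R^4)$ for some $\beta>0$, and smooth outside $\supp\rho$.
\item[(b)] Near $\supp\rho$, $u$ is a positive multiple of
$\partial_0+c^{-1}\omega\xi$. The angular velocity $\omega$ is an invariant
$C^2$ function.
\item[(c)] As $|x|\to\infty$,
$g_{ab}=\eta_{ab}+2c^{-2}M_{\rm ADM}|x|^{-1}\delta_{ab}+O(|x|^{-3/2})$, and this
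expansion can be differentiated any number of times.
\end{itemize}
The Einstein equations hold pointwise. The Euler equations hold pointwise in
$\{\rho>0\}$ and in the sense of distributions on $\R^4$. The rest mass and the
angular momentum are
\[
\int_{\R^3}\rho u^0\sqrt{-\det g}\ud x\qquad\text{and}\qquad
c^{-1}\int_{\R^3}T^0{}_a\xi^a\sqrt{-\det g}\ud x .
\]
As usual \cite{FS}, a relativistic rotation law is a relation between $\omega$
and $F=c\,u^0g(u,\xi)$, whose Newtonian value is $r^2\omega$. We say that a star
\emph{obeys the law $\Omega$} if there is a function $s$ such that
\begin{equation}\label{law}
\omega=\Omega(s),\qquad F=s\,\Omega(s)\qquad\text{on }\supp\rho .
\end{equation}
For instance, $\Omega(s)=\Omega_0/(1+s/r_0^2)$ satisfies $(\Omega)$ for all
$\Omega_0,r_0>0$. It gives $F=r_0^2(\Omega_0-\omega)$, the law of Komatsu,
Eriguchi and Hachisu \cite{KEH} that is commonly used in computations.

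\begin{theorem}\label{Th1}
Assume $(p_1)$, $(p_2)$ and $(\Omega)$, and let $M>0$.
\begin{itemize}
\item[(i)] There is $c_0$ such that, for every $c\geq c_0$, system \eqref{EE}
has a rotating star $(g_c,\rho_c,u_c)$ that obeys the law $\Omega$. Its rest
mass and its ADM mass are $M+O(c^{-2})$.
\item[(ii)] Every sequence $c\to\infty$ has a subsequence along which
$\rho_c\to\rho$ and $c^2(g_c-\eta)_{ab}\to2U_\rho\delta_{ab}$ uniformly. The
limit $\rho$ solves \eqref{EP} and minimizes \eqref{AB} among bounded, compactly
supported symmetric densities of mass $M$.
\item[(iii)] There is $V_0$, depending only on $p$ and $M$, such that $\rho_c=0$
wherever $V(r)\geq V_0$.
\end{itemize}
\end{theorem}

\noindent
By (iii), multiplying $\Omega$ by a large constant produces stars with an
arbitrarily wide hole around the axis. For the second result we put
\[
\cI(\rho)=\int_{\R^3}r^2\rho\ud x,\qquad
\cT(\rho)=\frac{J^2}{2\cI(\rho)},\qquad
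\cW(\rho)=\frac12\int_{\R^3}\rho U_\rho\ud x .
\]

\begin{theorem}\label{Th2}
Assume $(p_1)$ and let $M>0$. There is $J_0$ such that the following holds for
every $J\geq J_0$.
\begin{itemize}
\item[(i)] There is $c_0$ such that, for every $c\geq c_0$, system \eqref{EE}
has a rotating star $(g_c,\rho_c,u_c)$ with constant angular velocity, rest mass
$M$ and angular momentum $J$. The support of $\rho_c$ in $\R^3$ is a solid torus
with $C^2$ boundary.
\item[(ii)] Every sequence $c\to\infty$ has a subsequence along which
$\rho_c\to\rho$ and $c^2(g_c-\eta)_{ab}\to2U_\rho\delta_{ab}$ uniformly, where
$\rho$ solves \eqref{EP} with $\Omega\equiv J/\cI(\rho)$. These limits satisfy
$\cT(\rho)/\cW(\rho)\to1/2$ as $J\to\infty$.
\end{itemize}
\end{theorem}

\noindent
The ratio $\cT/\cW$ of kinetic to gravitational energy is the usual measure of
rotation. It is near $0$ for the stars of Theorem B, and the virial identity
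bounds it by $1/2$.

\begin{remark}
Both theorems concern weak gravitational fields, and $c_0$ is not explicit. We
make no claim about strong fields or stability. For $p=k\rho^{1+1/n}$,
multiplying lengths by $c^{n-1}$ and densities by $c^{-2n}$ turns our solutions
into solutions of the same shape with speed of light $1$.
\end{remark}

\noindent
The strategy is taken from the work of Zhang, do \'O and Squassina \cite{ZOS} on
weakly coupled Schr\"odinger--Poisson systems, which builds on Byeon and
Jeanjean \cite{BJ}. One perturbs the whole compact set of ground states of the
limit problem instead of a single solution. The perturbed level is defined on a
class that is bounded uniformly in the parameter, and a deformation argument
gives a solution near that compact set. Here the parameter is $1/c$ and the
level is a minimum. The uniform bounds are needed even to define the functional.

The Einstein action is degenerate and strongly indefinite, so the metric has to
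be eliminated first. The Einstein equations cannot be used for this, because
they have no stationary solution for matter out of equilibrium. We therefore add
a gauge fixing term to the action. The resulting equations are solvable for
every density in the class and remain variational. The added term is shown to
vanish at a minimizer.

Several other ingredients are borrowed. Variational principles for relativistic
rotating stars go back to Hartle and Sharp \cite{HS} and Bardeen \cite{Bar}. The
harmonic gauge and its recovery from the Bianchi identity are used as in
\cite{Hei,ABS}. Our deformation is a damped step of the self-consistent field
iteration, in the spirit of \cite{CL}. Proposition \ref{pAB} adapts arguments of
\cite{AB}, and minimization at fixed angular momentum with a restricted support
follows \cite{McC}. Theorems A and B are not used in the proofs.

\vskip0.1in
Section 2 sets up the reduced functional and studies the Newtonian minimizers.
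\newline
Section 3 defines the relativistic level and shows that it is attained.
\newline
Section 4 removes the constraints and the gauge term, and proves Theorems
\ref{Th1} and \ref{Th2}.

\vskip0.1in
\noindent{\bf Notations.}
\begin{itemize}
\item $\e=1/c$, $t^+=\max\{t,0\}$, $\jx=(1+|x|^2)^{1/2}$, and $\|\cdot\|_q$ is
the norm of $L^q(\R^3)$.
\item Tensor indices $a,b,k,l$ run from $0$ to $3$, and $i$ from $1$ to $3$.
Round brackets denote symmetrization. Without an index, $\nabla$ is the
Euclidean gradient in $x$.
\item $\hat h^{ab}=(\eta^{ak}\eta^{bl}-\frac12\eta^{ab}\eta^{kl})h_{kl}$ for a
symmetric $4\times4$ matrix $h$.
\item $Y$ is the space of fields of such matrices on $\R^3$ with
$\|h\|:=\sum_{j=0}^2\|\jx^j\nabla^jh\|_4<\infty$.
\end{itemize}

\section{Preliminaries and functional setting}

\noindent
We treat both theorems together, and call their settings Case I and Case II. In
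Case II all densities will be less than $2$. We may therefore change $p$ on
$(2,\infty)$ and assume $(p_2)$ in both cases. We have $p=\rho A'-A$ and
$A''=p'/\rho$. Thus $A$ is strictly convex and $\rho^{-1/3}A'(\rho)\to\infty$ as
$\rho\to\infty$. On bounded intervals, $A$, $A'$, $A''$ are comparable to
$\rho^\gamma$, $\rho^{\gamma-1}$, $\rho^{\gamma-2}$, and the functions $A$, $p$,
$\rho A'$ are Lipschitz. The function
\[
\Phi(t):=(A')^{-1}(t^+),\qquad t\in\R,
\]
is locally H\"older continuous, and $p\circ\Phi\in C^1(\R)$ with
$(p\circ\Phi)'=\Phi$.

Let $D=\{\ell_1\le r\le\ell_2,\ |z|\le\ell_3\}$, with $\ell_1=0$ in Case I and
$\ell_1>0$ in Case II, and let $\Lambda>M/|D|$. They will be fixed,
independently of $\e$, in Propositions \ref{pAB} and \ref{pring}. Our bounded
class is
\[
\cK=\Big\{\sigma\in L^\infty(\R^3):\ \sigma\text{ is symmetric},\
0\le\sigma\le\Lambda1_D,\ \int\sigma\ud x=M\Big\}.
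\]
The following facts are standard. In the notation of \cite{Bart}, $Y$ is
$W^{2,4}_{-3/4}$.

\begin{lemma}[see \cite{Bart,McO}]\label{lY}
Smooth compactly supported fields are dense in $Y$. The space $Y$ embeds in
$C^{1,1/4}_{\rm loc}$, and $|h|+\jx|\nabla h|\le C\jx^{-3/4}\|h\|$. The
Laplacian is an isomorphism from $Y$ onto $\{\psi:\jx^2\psi\in L^4\}$.
\end{lemma}

\noindent
The field variable is $y=h\in Y$ in Case I and $y=(h,\lambda)\in Y\times\R$ in
Case II. Terms and equations involving $\lambda$ are to be omitted in Case I.
For $\sigma\in\cK$, let $y^0_\sigma$ be given by
\[
h_{ab}=2U_\sigma\delta_{ab},\qquad\lambda=J/\cI(\sigma).
\]
Let $\cB$ be the closed ball about $0$ of radius
$1+\sup_{\cK}\|y^0_\sigma\|$. From now on $y\in\cB$ and $\e$ is small.
Constants do not depend on $\e$, $y$ or $\sigma$.

We define an $x^0$-independent metric $g$, with $v:=\sqrt{-\det g}$, by
\[
\fg^{ab}:=vg^{ab}=\eta^{ab}-\e^2\hat h^{ab},
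\qquad\text{and we put}\qquad Z_a:=\eta_{ab}\,\partial_i\fg^{ib}.
\]
Then $g$ is a smooth function of $\e^2h$, and $g=\eta+\e^2h+O(\e^4|h|^2)$. For
$x\in D$ and $\omega\in\R$ let
\[
K=\partial_0+\e\omega\xi,\qquad N=\sqrt{-g(K,K)},\qquad u=K/N,\qquad
F=\e^{-1}N^{-2}g(K,\xi).
\]
These are smooth functions of $(\e,x,h(x),\omega)$ up to $\e=0$, and
\begin{equation}\label{NF}
N^2=1-\e^2(h_{00}+\omega^2r^2)+O(\e^3),\qquad F=\omega r^2+O(\e),\qquad
\partial_\omega\log N=-\e^2F .
\end{equation}

In Case I, insert $\omega=\Omega(s)$. The equation $s=F/\Omega(s)$ reduces to
$s=r^2$ at $\e=0$. By the implicit function theorem it has a unique solution
$s=s(\e,x,h(x))$ near $r^2$, and this solution is smooth. With this $s$, the
relations \eqref{law} hold, and we set
\[
\tN=N\exp\Big(\e^2V(0)+\e^2\int_0^st\,\Omega(t)\Omega'(t)\ud t\Big).
\]
In Case II we set $\omega=\lambda$ and $\tN=N$. In both cases, for variations of
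$x$ and $h$,
\begin{equation}\label{frozen}
\mathrm d\log\tN=\mathrm d\log N\big|_{\omega\text{ fixed}} .
\end{equation}
Indeed, in Case I the two sides differ by
$\e^2(s\Omega-F)\Omega'\,\mathrm ds=0$. By \eqref{NF} we can write
$\tN=1+\e^2w$, with $w$ smooth up to $\e=0$. At $\e=0$,
\begin{equation}\label{w0}
w=-\tfrac12h_{00}+V(r)\quad\text{(Case I)},\qquad
w=-\tfrac12h_{00}-\tfrac12\lambda^2r^2\quad\text{(Case II)}.
\end{equation}

Given $\sigma\in\cK$, put $\rho=\tN\sigma/v$ and define $T_{ab}$ as in
\eqref{EE}. Both vanish outside $D$. We introduce
\begin{align*}
\cF_\e(y,\sigma)&=\int_D\big(w\sigma+vA(\tN\sigma/v)\big)\ud x,\\
\cG_\e(h)&=-\frac1{16\pi\e^4}\int_{\R^3}
\Big(\fg^{ab}\big(\Gamma^k_{al}\Gamma^l_{bk}-\Gamma^k_{ab}\Gamma^l_{kl}\big)
-\frac12\eta^{ab}Z_aZ_b\Big)\ud x,\\
\cE_\e(y,\sigma)&=\cG_\e(h)+\cF_\e(y,\sigma)+\lambda J ,
\end{align*}
where $\Gamma^k_{ab}$ are the Christoffel symbols of $g$. The functional $\cF_0$
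is well defined. We define $\cE_0$ by taking
$\cG_0(h)=\frac1{64\pi}\int\nabla h_{ab}\cdot\nabla\hat h^{ab}\ud x$.

\begin{lemma}\label{lvar}
The functional $\cE_\e(\cdot,\sigma)$ is of class $C^1$ on $\cB$, its derivative
is Lipschitz uniformly in $\sigma\in\cK$, and $\cE_\e=\cE_0+O(\e)$. For $\e>0$,
its critical points are the solutions of
\begin{align}
\Ric_{ab}+\partial_{(a}Z_{b)}&=8\pi\e^4\big(T_{ab}-\tfrac12g_{ab}\tr_gT\big),
\label{red1}\\
J&=\int_Dv\rho\big(1+\e^2A'(\rho)\big)F\ud x .\label{red2}
\end{align}
The right side of \eqref{red2} equals $\e\int T^0{}_a\xi^av\ud x$.
\end{lemma}

\begin{proof}
The integrand of $\cG_\e$, including the factor $\e^{-4}$, is a quadratic form
in $\nabla h$ whose coefficients are smooth functions of $\e^2h$. Since
$\|h\|_\infty+\|\nabla h\|_2\le C\|h\|$, the functional $\cG_\e$ is smooth with
bounded derivatives on $\cB$. The regularity of $\cF_\e$ follows from the
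Lipschitz continuity of $A$ and $\rho A'$, and clearly $\cF_\e=\cF_0+O(\e)$.

The $\Gamma\Gamma$ term differs from the Hilbert Lagrangian by a divergence, and
its first variation is $\Ric_{ab}\delta\fg^{ab}$ up to a divergence
\cite[\S\S93, 95]{LL}. These divergences are spatial, since nothing depends on
$x^0$. By density,
\begin{equation}\label{dG}
\delta\cG_\e=-\frac1{16\pi\e^4}\int
\big(\Ric_{ab}+\partial_{(a}Z_{b)}\big)\delta\fg^{ab}\ud x .
\end{equation}
The part of $\Ric_{ab}$ that is linear in $h$ is
$-\frac12\e^2\Delta h_{ab}-\partial_{(a}Z_{b)}$. Hence
\begin{equation}\label{Q}
\begin{gathered}
\Ric_{ab}+\partial_{(a}Z_{b)}=-\tfrac12\e^2\big(\Delta h+\e^2Q(h)\big)_{ab},\\
Q(h)=q_1(\e^2h)[h,\nabla^2h]+q_2(\e^2h)[\nabla h,\nabla h],
\end{gathered}
\end{equation}
where $q_1,q_2$ are smooth families of bilinear maps. By \eqref{dG} and
\eqref{Q}, the quadratic part of $\cG_\e$ has the same first variation as
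$\cG_0$. Thus $\cG_\e=\cG_0+O(\e^2)$.

The integrand of $\cF_\e$ equals $v(c^2\rho+A(\rho))-c^2\sigma$. At fixed
$\sigma$, its variation is
\[
-p\,\delta v+v(c^2\rho+A+p)\,\delta\log\tN .
\]
If $h$ varies, then $\delta\log\tN=-\frac12u^au^b\delta g_{ab}$ by
\eqref{frozen}. The variation is then
\[
-\tfrac12vT^{ab}\delta g_{ab}
=\tfrac12\big(T_{ab}-\tfrac12g_{ab}\tr_gT\big)\delta\fg^{ab},
\]
which gives \eqref{red1}. If $\lambda$ varies, then
$\delta\log\tN=-\e^2F\delta\lambda$, which gives \eqref{red2}. The last
assertion follows from $u^0g(u,\xi)=\e F$.
\end{proof}

\begin{lemma}\label{lred}
For small $\e>0$ and every $\sigma\in\cK$, equations \eqref{red1}--\eqref{red2}
have a unique solution $y_\sigma\in\cB$. Its component $h$ is invariant, and
\[
\|y_\sigma-y_\sigma^0\|\le C\e,\qquad
\|y_\sigma-y_\tau\|\le C\|\sigma-\tau\|_4\qquad(\sigma,\tau\in\cK).
\]
\end{lemma}

\begin{proof}
We have $\e^2T_{ab}=\rho u_au_b+\e^2(\rho A'u_au_b+pg_{ab})$. The term
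$\rho u_au_b$ is $\sigma$ times a smooth function of $(\e,x,h(x),\lambda)$ that
equals $\delta_a^0\delta_b^0$ at $\e=0$. By \eqref{NF} and \eqref{Q}, the
equations therefore take the form
\begin{equation}\label{fix}
-\Delta h_{ab}=8\pi\sigma\delta_{ab}+\e S_{ab}(y,\sigma)+\e^2Q_{ab}(h),\qquad
\lambda=\frac J{\cI(\sigma)}+\e S_*(y,\sigma).
\end{equation}
Here $S$ and $S_*$ map $\cB\times\cK$ into $L^4(D)$ and $\R$. They are bounded
and Lipschitz, uniformly in $\e$, when $\cK$ carries the $L^4$ distance. By
Lemma \ref{lY}, on $\cB$,
\begin{equation}\label{Qest}
\big\|\jx^{11/4}\big(Q(h)-Q(h')\big)\big\|_4\le C\|h-h'\|,\qquad Q(0)=0 .
\end{equation}
After inverting the Laplacian, \eqref{fix} becomes
$y=y_\sigma^0+\e\,\mathcal N_\e(y,\sigma)$, with $\mathcal N_\e$ uniformly
bounded and Lipschitz. The contraction principle gives $y_\sigma$ and the two
estimates.

Each map in the definition of invariance preserves $\eta$ and $\sigma$, and
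sends the pair $(\partial_0,\xi)$ to $\pm(\partial_0,\xi)$. So it maps solutions
in $\cB$ to solutions in $\cB$. By uniqueness, $h$ is invariant.
\end{proof}

\noindent
For a fixed field, the problem for the density is convex.

\begin{lemma}\label{lconv}
Let $\e\geq0$ be small and let $y\in\cB$, with $h$ invariant. Then
$\cF_\e(y,\cdot)$ has a unique minimizer $\tau$ on $\cK$, and every minimizing
sequence converges to $\tau$ in $L^4$. There is a constant $\alpha$, with
$|\alpha|\le C$, such that on $D$
\begin{equation}\label{EL}
\tau=\min\Big\{\Lambda,\frac v{\tN}\Phi(H)\Big\},\qquad
H=-\frac{w+\alpha}{\tN}.
\end{equation}
\end{lemma}

\begin{proof}
For each $\alpha$, formula \eqref{EL} defines a continuous symmetric function on
$D$. Its integral is continuous in $\alpha$. It equals $0$ for $\alpha\geq C$
and $\Lambda|D|$ for $\alpha\le-C$, so it equals $M$ for some $\alpha$. For this
$\alpha$, the number $\tau(x)$ is the unique minimizer on $[0,\Lambda]$ of the
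strictly convex function
\[
t\mapsto\varphi(x,t)=(w+\alpha)t+vA(\tN t/v).
\]
For $\sigma\in\cK$ we have
$\cF_\e(y,\sigma)-\cF_\e(y,\tau)=\int_D(\varphi(x,\sigma)-\varphi(x,\tau))\ud x$.
By compactness, $\varphi(x,t)-\varphi(x,\tau(x))$ has a positive lower bound on
$\{|t-\tau(x)|\geq\delta\}$ for each $\delta>0$. Minimizing sequences thus
converge to $\tau$ in measure, and hence in $L^4$.
\end{proof}

\noindent
We turn to the limit problem. For $\sigma\in\cK$, put
\begin{align*}
E(\sigma)&=\int\big(A(\sigma)+V\sigma\big)\ud x-\cW(\sigma),&
\Theta_\sigma&=-V&&\text{(Case I)},\\
E(\sigma)&=\int A(\sigma)\ud x+\cT(\sigma)-\cW(\sigma),&
\Theta_\sigma&=\frac{J^2r^2}{2\cI(\sigma)^2}&&\text{(Case II)}.
\end{align*}
Let $b=\inf_{\cK}E$, and let $\cS$ be the set of minimizers.

\begin{lemma}\label{lS}
The set $\cS$ is nonempty and compact in $C(D)$. Every $\sigma\in\cS$ is
nonincreasing in $|z|$ and satisfies, for some constant $\alpha$,
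\begin{equation}\label{EL0}
\sigma=\min\{\Lambda,\Phi(H)\},\qquad H=U_\sigma+\Theta_\sigma-\alpha
\qquad\text{on }D .
\end{equation}
\end{lemma}

\begin{proof}
The set $\cK$ is weakly compact in $L^4$. The term $\int A(\sigma)$ is weakly
lower semicontinuous and the other terms of $E$ are weakly continuous. So $\cS$
is nonempty and weakly compact. By the first order condition, $\sigma\in\cS$
minimizes the convex functional
\[
\tau\mapsto\int\big(A(\tau)-(U_\sigma+\Theta_\sigma)\tau\big)\ud x
=\cF_0(y^0_\sigma,\tau).
\]
Lemma \ref{lconv} gives \eqref{EL0}. Hence $\cS$ is equicontinuous, and so
compact.

Steiner symmetrization in $z$ preserves $\cK$ and all terms of $E$ except $\cW$.
On two distinct vertical lines, $|x-x'|^{-1}$ is a strictly decreasing function
of $|z-z'|$. By the strict Riesz inequality \cite[Theorem 3.9]{LiebLoss}, the
restriction of a minimizer to almost every vertical line is a translate of its
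symmetric decreasing rearrangement. Being even, it is nonincreasing in $|z|$.
\end{proof}

\noindent
We shall choose $D$ and $\Lambda$ so that the constraints are inactive on the
whole of $\cS$. Precisely, we require that, for every $\sigma\in\cS$ and every
$H$ as in \eqref{EL0},
\begin{equation}\label{free}
H<A'(\Lambda)\ \text{ on }D,\qquad H<0\ \text{ on }\partial D .
\end{equation}

\begin{proposition}\label{pAB}
In Case I there are $\Lambda$, depending only on $p$ and $M$, and $D$ such that
\eqref{free} holds. Moreover, $H<0$ where $V\geq A'(\Lambda)$, and the elements
of $\cS$ minimize \eqref{AB} among all bounded, compactly supported symmetric
densities of mass $M$.
\end{proposition}

\begin{proof}
Splitting the convolution at a suitable radius gives
\begin{equation}\label{Ubound}
U_\tau\le C_1\|\tau\|_1^{2/3}\|\tau\|_\infty^{1/3},
\end{equation}
with an absolute constant $C_1$. Fix $\Lambda$ such that
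$A'(t)>C_1M^{2/3}t^{1/3}$ for all $t\geq\Lambda$. Let
$D=D_\ell=\{r\le\ell,\ |z|\le\ell\}$, with $\ell$ large, and let $\sigma\in\cS$.
The constants below are independent of $\ell$ and $\sigma$.

Suppose that $U_\sigma(x)\geq\delta>0$. The part of $\sigma$ in the ball
$B(x,2M/\delta)$ contributes at least $\delta/2$ to $U_\sigma(x)$. By
\eqref{Ubound}, its mass is at least some $m_\delta>0$. The mass in the ball
does not decrease if the ball is rotated about the axis, or if its center is
moved vertically towards $z=0$. At most $M/m_\delta$ of these balls can be
disjoint. Hence there is $\ell_\delta$ such that
\begin{equation}\label{Usmall}
U_\sigma(x)<\delta\qquad\text{for }|x|\geq\ell_\delta .
\end{equation}

The uniform density of mass $M$ on $P_R=\{R\le r\le2R,\ |z|\le R\}$ has energy
at most $CR^{-3(\gamma-1)}+MV(R)-1/(CR)$. This is negative for large $R$. So
$b\le-1/C$ for all large $\ell$, and therefore $\sup U_\sigma\geq1/C$. By the
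preceding paragraph, a fixed ball contains a fixed positive amount of the mass.
Thus $U_\sigma\geq1/(C\jx)$.

If $2R\le\ell$, then $P_R$ contains a point where $\sigma\le CR^{-3}$. For large
$R$, at that point \eqref{EL0} gives
\[
\alpha\geq U_\sigma-V-A'(\sigma)\geq\frac1{CR}-V(R)-CR^{-3(\gamma-1)} .
\]
Fixing $R$ large, we obtain $\alpha\geq\alpha_0>0$ for all large $\ell$. Then
$H\le U_\sigma-V-\alpha_0$, and $U_\sigma<A'(\Lambda)$ by \eqref{Ubound}.
Together with \eqref{Usmall}, this proves \eqref{free} for large
$\ell>\ell_{\alpha_0}$. It also shows that $H<0$ where $V\geq A'(\Lambda)$. We
fix such an $\ell$.

Any bounded, compactly supported competitor $\tau$ lies in the class defined by
some $\Lambda'\geq\Lambda$ and $D_{\ell'}$. Take $\ell'\geq\ell$ so large that
the above argument applies to this class, and let $\sigma'$ be a minimizer in
it. Its constant $\alpha$ is positive, so
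$A'(\|\sigma'\|_\infty)\le C_1M^{2/3}\|\sigma'\|_\infty^{1/3}$. Hence
$\sigma'<\Lambda$, and $\sigma'$ is also a minimizer for $(\Lambda,D_{\ell'})$.
It is then supported in $\{|x|\le\ell_{\alpha_0}\}\subset D$. Thus
$b\le E(\sigma')\le E(\tau)$.
\end{proof}

\begin{proposition}\label{pring}
In Case II let $\Lambda=1$. For every large $J$ there is $D$ such that
\eqref{free} holds. For every $\sigma\in\cS$ and every $H$ as in \eqref{EL0},
$\nabla H\neq0$ on $\{H=0\}$ and $\Sigma=\{x\in D:H\geq0\}$ is a solid torus.
Moreover, $\cT/\cW\to1/2$ uniformly on $\cS$ as $J\to\infty$.
\end{proposition}

\begin{proof}
Put $n=1/(\gamma-1)\in(0,3)$ and $\theta=(3-n)/10$. For $R>1$ let
\[
a=R^{1-5\theta},\qquad L=\log\frac Ra=5\theta\log R,\qquad
\kappa=\frac{M^2L}{2\pi R}.
\]
Note that $Ra^2=R^n$. Determine $R$ by $J^2=MR^2\kappa$, and take
$D=\{|r-R|\le R/10,\ |z|\le R/10\}$. We argue along an arbitrary sequence
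$J\to\infty$, with arbitrary choices of $\sigma\in\cS$ and $H$, and may pass to
subsequences. Constants are independent of $J$.

Let $d=d(x,x')$ be the distance between $(r,z)$ and $(r',z')$. For $x,x'\in D$,
the mean of $|x-x'|^{-1}$ over the rotations of $x'$ is
\begin{equation}\label{ker}
\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\mathrm d\phi}{\sqrt{d^2+4rr'\sin^2(\phi/2)}}
=\frac1{\pi r}\log\frac Rd+O\Big(\frac1R\Big).
\end{equation}
Consider the uniform density of mass $M$ on $\{(r-R)^2+z^2\le a^2\}$. It has
$\int A=O(1/R)$, $\cT=(\frac12+o(1))\kappa$ and $\cW\geq(1+o(1))\kappa$. Hence
\begin{equation}\label{bup}
b\le\big(-\tfrac12+o(1)\big)\kappa .
\end{equation}

\emph{Step 1: the density is small.} Since $\sigma\le1$, splitting the integral
at $d=R^{-1/2}$ and using \eqref{ker} gives $U_\sigma\le C\kappa$ on $D$. Also
$0\le\Theta_\sigma\le C\kappa$. At some point of $D$ we have
$\sigma\le CR^{-3}$, and there $H\le CR^{-3/n}\le\kappa$. Therefore
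\begin{equation}\label{small}
H\le C\kappa<A'(1),\qquad\sigma=\Phi(H)\le CL^nR^{-n}\qquad\text{on }D .
\end{equation}
The mass per unit area in the $(r,z)$-plane is thus at most $CL^na^{-2}$.
Splitting at $d=aL^{-n/2}$, we get
$\int(\log(a/d))^+\sigma(x')\ud x'=O(\log L)$. Consequently, uniformly on $D$,
\begin{equation}\label{Uup}
U_\sigma(x)\le\frac1{\pi r}\int\min\Big\{L,\log\frac Rd\Big\}\sigma(x')\ud x'
+o(\kappa).
\end{equation}

\emph{Step 2: the mass concentrates on one circle.} Let $\mu$ be a weak limit of
the images of $M^{-1}\sigma\,\mathrm dx$ under $x\mapsto(t,\zeta)=(r/R,z/R)$. It
is a probability measure on $[0.9,1.1]\times[-0.1,0.1]$. Let
$\mu_1\geq\mu_2\geq\dots$ be the masses of its atoms, located at
$(t_j,\zeta_j)$. In \eqref{Uup}, the region $d>\delta R$ contributes $o(\kappa)$
for each $\delta>0$. Letting $J\to\infty$ and then $\delta\to0$, we find
$\limsup\cW/\kappa\le\sum_j\mu_j^2/t_j$. By \eqref{bup},
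\begin{equation}\label{lim}
\limsup\frac1\kappa\int A(\sigma)\ud x+\frac1{2\int t^2\ud\mu}
-\sum_j\frac{\mu_j^2}{t_j}\le-\frac12 .
\end{equation}
In particular $\mu$ has an atom. Put $q=1-\mu_1$. We have
$\sum_j\mu_j^2\le1-q$, $|t_j^{-1}-t_1^{-1}|\le0.21$ and
$|\int t^2\ud\mu-t_1^2|\le0.4\,q$. It follows that
\[
\sum_j\frac{\mu_j^2}{t_j}\le\frac{1-q}{t_1}+0.21\,q\le\frac1{t_1}-\frac{2q}3,
\qquad
\frac1{2\int t^2\ud\mu}\geq\frac1{2t_1^2}-\frac q3 .
\]
So the last two terms on the left of \eqref{lim} add up to at least
$-\frac12+\frac12(t_1^{-1}-1)^2+\frac q3$. Hence $q=0$, $t_1=1$ and
$\int A(\sigma)=o(\kappa)$. By evenness, $\mu$ is the Dirac mass at $(1,0)$.
Using \eqref{bup} again,
\[
\cT=\big(\tfrac12+o(1)\big)\kappa,\qquad\cW=(1+o(1))\kappa,\qquad
\Theta_\sigma=\frac\kappa{2M}\Big(\frac{r^2}{R^2}+o(1)\Big).
\]
This proves the last assertion of the proposition. Since $H=A'(\sigma)$ where
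$\sigma>0$, and $\sigma A'(\sigma)\le CA(\sigma)$, we also have
\[
\alpha M=2\cW+\cT-\int\sigma A'(\sigma)\ud x=\big(\tfrac52+o(1)\big)\kappa .
\]
Fix $\delta>0$. At distance at least $\delta R$ from the circle $\{r=R,z=0\}$,
estimate \eqref{Uup} gives $U_\sigma=o(\kappa)$, so $H<0$ there. With
\eqref{small}, this proves \eqref{free}. It also shows that $r/R\to1$ uniformly
on $\Sigma$.

\emph{Step 3: the radial attraction.} For $x\in\Sigma$ we have
\[
U_\sigma(x)\geq\alpha-\Theta_\sigma(x)=(1+o(1))\frac{ML}{\pi R}.
\]
Since $\log(R/d)\le4L/5$ for $d\geq aR^\theta$, \eqref{Uup} shows that more than
half of the mass lies in $\{x':d(x,x')<aR^\theta\}$. Any two of these sets
intersect, so $d\le2aR^\theta$ on $\Sigma\times\Sigma$.

Let $\sigma_1$ be the part of $\sigma$ on one side of a cylinder $\{r=r_*\}$,
and suppose that its mass is at least $M/2$. Let $x\in\Sigma$ lie on the
cylinder or on its other side. The layer $|r'-r_*|\le aR^{-2\theta}$ has mass at
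most $CL^nR^{-\theta}=o(1)$. For $x'\in\Sigma$, the mean of $|x-x'|^{-3}$ over
the rotations of $x'$ is at least $1/(CRa^2R^{2\theta})$, as one sees from the
angles $|\phi|\le aR^{\theta-1}$. Since $r^2-r'^2$ has one sign on
$\supp\sigma_1$,
\begin{equation}\label{pull}
\Big|\int\frac{r^2-r'^2}{|x-x'|^3}\sigma_1(x')\ud x'\Big|
\geq\frac{R\,aR^{-2\theta}}{CRa^2R^{2\theta}}=\frac{R^{\theta-1}}C .
\end{equation}
Observe that $\kappa=o(R^{\theta-1})$. With $X=(x_1,x_2)$ we have
$2X\cdot(X-X')=r^2-r'^2+|X-X'|^2$. Differentiating $U_\sigma$ and using
$U_\sigma,\Theta_\sigma=O(\kappa)$, we obtain
\begin{equation}\label{dH}
r\partial_rH(x)=-\frac12\int\frac{r^2-r'^2}{|x-x'|^3}\sigma(x')\ud x'+O(\kappa).
\end{equation}

\emph{Step 4: the shape of $\Sigma$.} Since $\sigma$ is nonincreasing in $|z|$,
reflection in the horizontal plane through $x$ gives
$\partial_zH=\partial_zU_\sigma<0$ for $z>0$. We write $H=H(r,z)$, and let
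$r_-<r_+$ be the extreme values of $r$ on $\supp\sigma$.

Suppose that $H(r_*,0)\le0$ for some $r_*\in(r_-,r_+)$. Then $\sigma$ vanishes
on $\{r=r_*\}$. This cylinder splits $\sigma$ into $\sigma_1+\sigma_2$, where
$\sigma_2$ has mass $m\in(0,M/2]$. The function $p(\sigma_2)$ is $C^1$, with
compact support and gradient $\sigma_2\nabla H$. Since
$p(\sigma)\le\sigma A'(\sigma)\le C\kappa\sigma$,
\[
\int\sigma_2\,r\partial_rH\ud x=-2\int p(\sigma_2)\ud x=O(m\kappa).
\]
Insert \eqref{dH} on the left. The interaction of $\sigma_2$ with itself
vanishes by antisymmetry. The interaction with $\sigma_1$ has modulus at least
$mR^{\theta-1}/C$, by \eqref{pull}. This is a contradiction.

Thus $H(\cdot,0)$ is positive on $(r_-,r_+)$ and nonpositive elsewhere. At any
zero of $H(\cdot,0)$, \eqref{pull} applies with $\sigma_1=\sigma$, and
\eqref{dH} gives $\partial_rH\neq0$. A zero outside $[r_-,r_+]$ would be an
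interior local maximum, so there is none. Hence $\nabla H\neq0$ on $\{H=0\}$.
The section of $\Sigma$ has the form $\{r_-\le r\le r_+,\ |z|\le z_+(r)\}$, with
$z_+$ continuous and positive exactly on $(r_-,r_+)$. It is a closed disk, so
$\Sigma$ is a solid torus.
\end{proof}

\section{The constrained level}

\noindent
From now on $D$ and $\Lambda$ are those of Proposition \ref{pAB} or, for a fixed
large $J$, of Proposition \ref{pring}. For small $\e>0$ we define
\[
E_\e(\sigma)=\cE_\e(y_\sigma,\sigma),\qquad b_\e=\inf_{\sigma\in\cK}E_\e(\sigma).
\]

\begin{proposition}\label{plevel}
We have $\sup_{\cK}|E_\e-E|\le C\e$. In particular, $b_\e\to b$ as $\e\to0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lvar} and \ref{lred},
$E_\e(\sigma)=\cE_0(y^0_\sigma,\sigma)+O(\e)$. For
$h_{ab}=2U_\sigma\delta_{ab}$, the only nonzero entry of $\hat h$ is
$\hat h^{00}=4U_\sigma$. So
$\cG_0(h)=\frac1{8\pi}\|\nabla U_\sigma\|_2^2=\cW(\sigma)$, while
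$-\frac12\int h_{00}\sigma=-2\cW(\sigma)$. In Case II,
$\lambda J-\frac12\lambda^2\cI(\sigma)=\cT(\sigma)$ for $\lambda=J/\cI(\sigma)$.
By \eqref{w0}, $\cE_0(y_\sigma^0,\sigma)=E(\sigma)$ in both cases.
\end{proof}

\noindent
The field $y_\sigma$ is a saddle point of $\cE_\e(\cdot,\sigma)$, and its
equation is nonlinear in $\sigma$. So the weak lower semicontinuity of $E_\e$ is
not evident. The following deformation estimate takes its place.

\begin{lemma}\label{ldef}
For $\sigma,\tau\in\cK$ and $t\in[0,1]$,
\[
E_\e\big(\sigma+t(\tau-\sigma)\big)\le E_\e(\sigma)
+t\big(\cF_\e(y_\sigma,\tau)-\cF_\e(y_\sigma,\sigma)\big)+Ct^2 .
\]
\end{lemma}

\begin{proof}
Let $\sigma_t=\sigma+t(\tau-\sigma)$. By Lemma \ref{lred},
$\|y_{\sigma_t}-y_\sigma\|\le Ct$. The derivative of $\cE_\e(\cdot,\sigma_t)$ is
Lipschitz and vanishes at $y_{\sigma_t}$. Hence
$E_\e(\sigma_t)\le\cE_\e(y_\sigma,\sigma_t)+Ct^2$. It remains to use the
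convexity of $\cF_\e(y_\sigma,\cdot)$.
\end{proof}

\begin{proposition}\label{pmin}
For small $\e>0$, the level $b_\e$ is attained at some $\sigma_\e\in\cK$ which
satisfies \eqref{EL} with $y=y_{\sigma_\e}$.
\end{proposition}

\begin{proof}
Let $E_\e(\sigma_j)\to b_\e$. Along a subsequence, $y_{\sigma_j}$ converges
weakly, and uniformly on $D$, to some $y\in\cB$ with $h$ invariant. Then
$\cF_\e(y_{\sigma_j},\cdot)\to\cF_\e(y,\cdot)$ uniformly on $\cK$. Let $\tau$ be
the minimizer of $\cF_\e(y,\cdot)$. Apply Lemma \ref{ldef} to $\sigma_j$ and
$\tau$. Its left side is at least $b_\e$, so
\[
\limsup_{j\to\infty}\cF_\e(y,\sigma_j)\le\cF_\e(y,\tau)+Ct
\qquad\text{for every }t\in(0,1].
\]
Thus $(\sigma_j)$ is a minimizing sequence for $\cF_\e(y,\cdot)$, and
$\sigma_j\to\tau$ in $L^4$ by Lemma \ref{lconv}. By Lemma \ref{lred},
$y_{\sigma_j}\to y_\tau$ strongly. Hence $y=y_\tau$ and $E_\e(\tau)=b_\e$. We
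take $\sigma_\e=\tau$.
\end{proof}

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}

\noindent
Let $H_\e$ and $\alpha_\e$ be associated with $\sigma_\e$ by \eqref{EL}. We
first show that $\sigma_\e$ approaches the compact set $\cS$.

\begin{proposition}\label{pconv}
Every sequence $\e\to0$ has a subsequence along which
\[
\sigma_\e\to\sigma\ \text{ uniformly},\qquad
\|y_{\sigma_\e}-y^0_\sigma\|\to0,\qquad H_\e\to H\ \text{ in }C^1(D),
\]
where $\sigma\in\cS$ and $H$ satisfy \eqref{EL0}.
\end{proposition}

\begin{proof}
We may assume that $\sigma_\e\rightharpoonup\sigma\in\cK$ weakly in $L^4$ and
that $\alpha_\e\to\alpha$. Then $U_{\sigma_\e}\to U_\sigma$ in $C^1(D)$ and
$\cI(\sigma_\e)\to\cI(\sigma)$. By Lemma \ref{lred} and \eqref{w0},
$H_\e\to H:=U_\sigma+\Theta_\sigma-\alpha$ in $C^1(D)$. By \eqref{EL},
$\sigma_\e\to\min\{\Lambda,\Phi(H)\}$ uniformly on $D$, and this limit must be
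$\sigma$. Proposition \ref{plevel} gives
$E(\sigma)=\lim E(\sigma_\e)=\lim b_\e=b$. Finally,
$y_{\sigma_\e}\to y_\sigma^0$ by Lemma \ref{lred}.
\end{proof}

\noindent
Let $(g,\rho,u)$ be the fields built from $\sigma_\e$ and $y_{\sigma_\e}$. By
Proposition \ref{pconv} and \eqref{free}, for all small $\e$,
\begin{equation}\label{inactive}
\rho=\Phi(H_\e)\ \text{ on }D,\qquad H_\e<0\ \text{ on }\partial D .
\end{equation}
Indeed, \eqref{inactive} cannot fail along a sequence $\e\to0$, since it
eventually holds along a subsequence. The definition of $H_\e$ and the identity
$\tN=1+\e^2w$ give the Bernoulli law
\begin{equation}\label{bern}
\tN\,(1+\e^2H_\e)=1-\e^2\alpha_\e\qquad\text{on }D .
\end{equation}

\begin{proposition}\label{pstar}
For small $\e>0$, $(g,\rho,u)$ is a rotating star, and
$M_{\rm ADM}=M+O(\e^2)$.
\end{proposition}

\begin{proof}
\emph{Regularity.} By Lemma \ref{lY} and \eqref{inactive}, $\rho$ and $T_{ab}$
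are H\"older continuous on $\R^3$ and are supported in the interior of $D$. By
\eqref{Q}, equation \eqref{red1} can be read as a linear system for
$h\in W^{2,4}_{\rm loc}$ with a H\"older continuous right side. Its principal
part $\Delta+\e^2q_1(\e^2h)[h,\nabla^2\,\cdot\,]$ has $C^1$ coefficients and is
close to the Laplacian. Interior Schauder theory for elliptic systems \cite{ADN}
gives $h\in C^{2,\beta}_{\rm loc}$. By iteration, $h$ is smooth outside
$\supp\rho$. Hence $u$, $\omega$ and $H_\e$ are of class $C^2$ on $D$, and
properties (a) and (b) hold.

\emph{The Euler equations.} The fields $\partial_0$ and $\xi$ are Killing. If
$\psi$ is a continuous invariant function, then $\psi u$ is a combination of
them with invariant coefficients. So $\nabla_a(\psi u^a)=0$ in the sense of
distributions in the interior of $D$. Each flow line of $u$ is an orbit of the
Killing field obtained by freezing $\omega$ in $K$. Its acceleration is
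therefore $\mathrm d\log N|_{\omega\text{ fixed}}$, which is
$\mathrm d\log\tN$ by \eqref{frozen}. By \eqref{inactive},
\[
c^2\rho+A+p=c^2\rho(1+\e^2H_\e),\qquad\partial_bp(\rho)=\rho\,\partial_bH_\e .
\]
Using \eqref{bern}, we obtain
\[
\nabla^aT_{ab}=c^2\rho(1+\e^2H_\e)\partial_b\log\tN+\rho\,\partial_bH_\e
=\frac{c^2\rho}{\tN}\,\partial_b\big(\tN(1+\e^2H_\e)\big)=0 .
\]
Since $T$ vanishes near $\partial D$, this holds on all of $\R^4$.

\emph{The gauge term vanishes.} By \eqref{red1},
\[
P_{ab}:=\partial_{(a}Z_{b)}-\tfrac12g_{ab}g^{kl}\partial_kZ_l
=8\pi\e^4T_{ab}-G_{ab}.
\]
By approximation, the contracted Bianchi identity holds in the sense of
distributions for $C^2$ metrics. Hence $\nabla^aP_{ab}=0$, that is,
\[
\partial_i\big(\fg^{ia}P_{ab}\big)=\tfrac12vP^{kl}\partial_bg_{kl}.
\]
If $g$ is replaced by $\eta$ in the coefficients, the left side becomes
$\frac12\Delta Z_b$. Therefore
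\[
\Delta Z=\partial_i\psi^i+\psi^0,\qquad|\psi^i|\le C\e^2|\nabla Z|,\qquad
|\psi^0|\le C\e^2|\nabla h||\nabla Z| .
\]
Since $y\in\cB$, we have $Z\in H^1(\R^3)$ and $\|\nabla h\|_3\le C$. Testing
with $Z$ and using the Sobolev inequality gives
\[
\|\nabla Z\|_2^2\le C\e^2\big(\|\nabla Z\|_2^2
+\|\nabla h\|_3\|\nabla Z\|_2\|Z\|_6\big)\le C\e^2\|\nabla Z\|_2^2 .
\]
So $Z=0$ for small $\e$, and \eqref{EE} holds.

\emph{Behavior at infinity.} For large $R$, the functions $R^{3/4}h(R\,\cdot)$
are bounded in $W^{2,4}$ on $\{1<|x|<4\}$. They solve the system
$\Delta h+\e^2Q(h)=0$ with $\e^2$ replaced by $\e^2R^{-3/4}$ throughout.
Schauder estimates give $\nabla^jh=O(|x|^{-3/4-j})$, and hence
$\nabla^j\Delta h=O(|x|^{-7/2-j})$, for all $j\geq0$. Since $h$ tends to zero,
it is the Newtonian potential of $-\Delta h$. Thus
\[
h_{ab}=\frac{m_{ab}}{|x|}+O(|x|^{-3/2}),\qquad
m_{ab}=-\frac1{4\pi}\int\Delta h_{ab}\ud x .
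\]
By interior estimates, this expansion can be differentiated. The identity $Z=0$
now gives $\hat m^{ib}x_i=0$ for all $x$. So only $\hat m^{00}$ can be nonzero,
which means that $m_{ab}=m_{00}\delta_{ab}$. This is property (c), with
$M_{\rm ADM}=m_{00}/2$.

Finally, $u_0=-1+O(\e^2)$ and $\rho=\sigma_\e(1+O(\e^2))$, so $S_{00}=O(\e)$ in
\eqref{fix}. By \eqref{Qest} and H\"older's inequality, $\|Q(h)\|_1\le C$.
Integrating \eqref{fix} gives $m_{00}=2M+O(\e^2)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Th1} concluded.}
Consider Case I. The star of Proposition \ref{pstar} satisfies \eqref{law} by
construction. Its rest mass is
\begin{equation}\label{rest}
\int\rho u^0v\ud x=\int\sigma_\e\frac{\tN}N\ud x=M+O(\e^2),
\end{equation}
which proves (i). Part (ii) follows from Propositions \ref{pconv} and \ref{pAB},
because $\rho=\sigma_\e+O(\e^2)$ and $c^2(g-\eta)=h+O(\e^2)$ uniformly. For
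(iii), take $V_0=A'(\Lambda)$. Every limit $H$ in Proposition \ref{pconv} is
negative on the compact set $D\cap\{V\geq V_0\}$. Hence so is $H_\e$ for all
small $\e$, and $\rho$ vanishes there by \eqref{inactive}.\qed

\vskip4pt
\noindent{\bf Proof of Theorem \ref{Th2} concluded.}
Consider Case II, with $J$ as large as Proposition \ref{pring} requires. The
star of Proposition \ref{pstar} has the constant angular velocity $\lambda$.
Since $\tN=N$, its rest mass is exactly $M$, by the first equality in
\eqref{rest}. Its angular momentum is $J$, by \eqref{red2}.

Let $H_\e\to H$ in $C^1(D)$ as in Proposition \ref{pconv}. By Proposition
\ref{pring}, $H<0$ on $\partial D$ and $0$ is a regular value of $H$. For small
$\e$ the same is true of $(1-t)H+tH_\e$, for all $t\in[0,1]$. Hence
$\supp\rho=\{H_\e\geq0\}$ has $C^2$ boundary and is isotopic to the solid torus
$\{H\geq0\}$. Every sequence $\e\to0$ has such a subsequence, so this holds for
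all small $\e$. This proves (i). Part (ii) follows from Propositions \ref{pconv}
and \ref{pring}.\qed

\end{document}
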